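\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ve}{\varepsilon}
\newcommand{\LFS}{\Lambda_{\mathrm{FS}}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\Log}{\operatorname{Log}_{\varepsilon}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[CKN inequalities with broken symmetry]{Caffarelli-Kohn-Nirenberg inequalities with broken symmetry: uniqueness of the optimizers and stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

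\begin{abstract}
Beyond the Felli-Schneider curve, the optimizers of the Caffarelli-Kohn-Nirenberg inequality are neither radial nor explicit. We prove that in all sufficiently large dimensions $N$, and for all weights in this region, the optimizer is unique up to the symmetries and nondegenerate, and the deficit controls the square of the distance to the optimizers. The same holds in every dimension if the exponent is smaller than a universal number $p_0>2$. We also determine the best constant in this region up to a factor $1+O(1/N)$. For all remaining parameters we prove stability with some power of the distance.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the following inequality of Caffarelli, Kohn and Nirenberg \cite{CKN}, which joins the Hardy inequality to the Sobolev inequality:
\begin{equation}\label{CKN}
\int_{\R^N}\frac{|\nabla w|^2}{|x|^{2a}}\,dx\ge S_{a,b}\left(\int_{\R^N}\frac{|w|^p}{|x|^{bp}}\,dx\right)^{2/p}.
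\end{equation}
Here $S_{a,b}$ is the best constant, and we always assume that
\begin{equation}\label{range}
N\ge2,\qquad a<a_c:=\frac{N-2}{2},\qquad a<b<a+1,\qquad p=\frac{2N}{N-2+2(b-a)}.
\end{equation}
Thus $2<p<2N/(N-2)$. We write $\|w\|_a^2$ for the left side of \eqref{CKN}, and $D_a$ for the completion of the real space $C_0^\infty(\R^N\setminus\{0\})$ in this norm. Catrina and Wang \cite{CW} proved that $S_{a,b}$ is attained in $D_a$, and they discovered that the optimizers need not be radial.

The substitution $u(t,\omega)=e^{(a_c-a)t}w(e^t\omega)$ turns \eqref{CKN} into
\[
\int_\Cy\left(|\nabla u|^2+\Lambda u^2\right)\ge S_{a,b}\left(\int_\Cy|u|^p\right)^{2/p},\qquad \Cy=\R\times\Sp^{N-1},\quad\Lambda=(a_c-a)^2 .
\]
Up to a constant factor, an optimizer satisfies
\begin{equation}\label{EL}
-\Delta u+\Lambda u=u^{p-1}\ \text{ on }\Cy,\qquad 0<u\in H^1(\Cy).
\end{equation}
It also has \emph{Morse index one}: the operator $L=-\Delta+\Lambda-(p-1)u^{p-2}$ has exactly one negative eigenvalue, counted with multiplicity. Felli and Schneider \cite{FS} showed that the radial solution
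\[
u_*(t)=\left(\tfrac{p\Lambda}{2}\right)^{\frac1{p-2}}\left(\cosh\left(\tfrac{p-2}{2}\sqrt\Lambda\,t\right)\right)^{-\frac2{p-2}}
\]
has larger index when $\Lambda>\LFS:=4(N-1)/(p^2-4)$. This is the exact threshold for symmetry:

\medskip
\textbf{Theorem (Dolbeault-Esteban-Loss \cite{DEL}).} \textit{If $\Lambda\le\LFS$, then every solution of \eqref{EL} is a translate of $u_*$.}
\medskip

The corresponding threshold for other powers of the gradient was recently found by Fan, Li and Zhang \cite{FLZ}. Much less is known in the symmetry breaking region $\Lambda>\LFS$. There the optimizers are axially symmetric \cite{LinWang,SW}. For fixed $N$ and $p$ they concentrate as $\Lambda\to\infty$, and can then be studied by perturbation of a Euclidean ground state \cite{CW}. The branch which bifurcates at $\LFS$ was investigated through expansions and numerical computations by Dolbeault and Esteban \cite{DE}. To our knowledge, there is no pair $(N,p)$ for which the literature gives uniqueness or nondegeneracy of the optimizers for all $\Lambda>\LFS$. One obstacle is that \eqref{EL} remains a partial differential equation in two variables after all symmetries have been used.

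The theory of stability stops at the same curve. Let $E_{a,b}$ be the set of optimizers of \eqref{CKN}, including $0$, and let
\[
\delta_{a,b}(w):=\|w\|_a^2-S_{a,b}\left(\int_{\R^N}\frac{|w|^p}{|x|^{bp}}\,dx\right)^{2/p},\qquad
d(w,E_{a,b}):=\inf_{v\in E_{a,b}}\|w-v\|_a .
\]
Following Brezis and Lieb \cite{BL} and Bianchi and Egnell \cite{BE}, one asks whether the deficit controls this distance. For the $L^2$ family of Caffarelli-Kohn-Nirenberg inequalities, Cazacu, Flynn, Lam and Lu \cite{CFLL} answered the analogous question by combining exact identities with Poincar\'e inequalities, and they found the sharp stability constant of the Heisenberg Uncertainty Principle. Do, Lam, Lu and Nguyen \cite{DLLN} treated the full range of parameters of that family. For \eqref{CKN}, Wei and Wu \cite{WW22,WW24} proved quadratic stability when $\Lambda<\LFS$. Frank and Peteranderl \cite{FP} showed that the optimal power of the distance is $4$ when $\Lambda=\LFS$. The dependence of these stability constants on the dimension was determined by Li and Wei \cite{LiWei}, after the work \cite{DEFFL} on the Sobolev inequality. All these results start from an explicit formula for the optimizers.

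Our first purpose is to classify the optimizers where no such formula is available. We call a solution $u$ of \eqref{EL} \emph{nondegenerate} if $\ker L$ consists only of the derivatives of $u$ along the translations and rotations of $\Cy$.

\begin{theorem}\label{T1}
There is a universal number $p_0>2$ with the following property. Assume \eqref{range}, $p<p_0$ and $\Lambda>\LFS$. Then, up to isometries of $\Cy$, equation \eqref{EL} has exactly one solution of Morse index one, and this solution is nondegenerate. Consequently there is a positive nonradial function $W$ such that
\[
E_{a,b}=\left\{cW(rRx):\ c\in\R,\ r>0,\ R\in O(N)\right\}.
\]
In particular, there is $N_0$ such that for $N\ge N_0$ these conclusions hold in the whole symmetry breaking region.
\end{theorem}

The last assertion follows from $p<2N/(N-2)$. It relies on the fact that $p_0$ depends neither on $\Lambda$ nor on $N$.

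Our second purpose is to carry the stability theory across the Felli-Schneider curve.

\begin{theorem}\label{T2}
Under the assumptions of Theorem \ref{T1}, there is $c(N,a,b)>0$ such that
\[
\delta_{a,b}(w)\ge c(N,a,b)\,d(w,E_{a,b})^2\qquad\text{for all }w\in D_a .
\]
The power $2$ is optimal. For arbitrary parameters in \eqref{range}, there are $c>0$ and $\alpha\ge2$, depending on $N,a,b$, such that
\begin{equation}\label{stab}
\|w\|_a^{\alpha-2}\,\delta_{a,b}(w)\ge c\,d(w,E_{a,b})^\alpha\qquad\text{for all }w\in D_a .
\end{equation}
\end{theorem}

Together with \cite{DEL,FP,WW22,WW24}, this completes the picture in high dimensions.

\begin{corollary}
Let $N\ge N_0$. For all $a,b$ in \eqref{range}, the optimizer of \eqref{CKN} is unique up to constant factors, dilations and rotations. The smallest exponent for which \eqref{stab} holds is $2$ if $\Lambda\ne\LFS$, and $4$ if $\Lambda=\LFS$.
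\end{corollary}

The proof also gives the best constant up to a factor $1+O(1/N)$, uniformly in the symmetry breaking region.

\begin{theorem}\label{T3}
There are universal constants $N_1$ and $C$ such that, for $N\ge N_1$ and $\Lambda>\LFS$,
\[
S_{a,b}=\left(\frac{Z\,|\Sp^{N-2}|}{p-2}\right)^{1-\frac2p}
\left[\left(\frac{\Lambda-a_c^2}{1-\tau}\right)^{1-\tau}\left(\frac{N-4}{p-2}\right)^{\tau}\right]^{\frac2p},\qquad \tau=\frac{(p-2)(N-2)}4,
\]
for some $Z\in[C^{-1},C]$.
\end{theorem}

Let us describe the method. In \cite{CFLL}, a known optimizer leads to a Poincar\'e inequality. We argue in the opposite direction. Morse index one is a Poincar\'e inequality for the unknown density $u^p$, and as $p\to2$ it forces asymptotic equality in the Heisenberg Uncertainty Principle in the variable $t$. We then show that $u$, suitably centered and rescaled, converges to a solution of a logarithmic equation in which the variables separate, however $N$ and $\Lambda$ behave.

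The limit alone does not decide the question, because it can be degenerate. This happens near the Felli-Schneider curve and near the Sobolev exponent. We use a Kazdan-Warner identity from which the distance to the Sobolev exponent factors out exactly. In high dimensions, its first variation excludes an additional zero mode away from the Felli-Schneider curve, and its third variation does so close to the curve. Uniqueness follows by continuation in $\Lambda$ down to $\LFS$.

Some of these ingredients have a history. Compactness as the equation becomes linear was used for uniqueness on bounded domains by Lin \cite{Lin}. The logarithmic limit of Euclidean ground states is due to Wang and Zhang \cite{WZ}. The scheme of nondegeneracy followed by continuation is that of Frank and Lenzmann \cite{FL}. The proof of \eqref{stab} adapts an argument of Engelstein, Neumayer and Spolaor \cite{ENS}.

Our results have two limitations. The numbers $p_0$, $N_0$, $N_1$ and the constants come from compactness and are not explicit. Also, when $N<N_0$ and $p\ge p_0$ we prove only \eqref{stab}, and not uniqueness.

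Section 2 contains the identities. In Section 3 we study the logarithmic limit and prove Theorem \ref{T3}. Theorems \ref{T1} and \ref{T2} are proved in Sections 4 and 5.

\section{Identities on the cylinder}

We use the notation
\[
m=N-1,\qquad \ve=\frac{p-2}2,\qquad \tau=\frac{\ve(m-1)}2,\qquad \eta=1-\tau .
\]
Thus $0<\eta\le1$ and $\LFS=m/(\ve(2+\ve))$. On $\Cy$ we put $z=\omega_N=\cos\theta$ and $o=(0,e_N)$. The rotation fields $\Omega_i=z\partial_{\omega_i}-\omega_i\partial_z$, $1\le i\le m$, and $\partial_t$ are Killing fields. A function is \emph{symmetric} if it depends only on $(|t|,z)$, and \emph{tame} if it is bounded together with all its derivatives.

Let $u$ solve \eqref{EL} and put $\ell=\log u$, $V=u^{p-2}$. We use the standard decay estimates, which follow from elliptic regularity and comparison with $e^{-\sqrt\Lambda|t|}(1-e^{-c|t|})$ for small $c>0$. First, $u$ is comparable to $e^{-\sqrt\Lambda|t|}$ and $\nabla\ell$ is tame. Second,
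\begin{equation}\label{decay}
\text{if $\phi\in H^1(\Cy)$ and $u^{1-p}L\phi$ is bounded (tame), then $\phi/u$ is bounded (tame).}
\end{equation}

\subsection{The ground state identity}

Let $\mu$ be the probability measure with density proportional to $u^p$. From now on $\av{\cdot}$, $\Var$ and $\|\cdot\|_q$ refer to $\mu$. Define
\[
\bar V=\frac{\int u^p}{\int u^2},\qquad \lambda=2\ve\bar V,\qquad \rho=\frac{\bar V}{V},\qquad
\Gamma(g)=\frac\rho\lambda|\nabla g|^2,\qquad \A g=-\frac{\operatorname{div}(u^2\nabla g)}{2\ve u^p}.
\]
Then $\av\rho=1$ and $\bar V>\Lambda$. For $\phi=ug\in H^1(\Cy)$, integration by parts gives
\begin{equation}\label{gs}
\int_\Cy\left(|\nabla\phi|^2+(\Lambda-V)\phi^2\right)=\int_\Cy u^2|\nabla g|^2,\qquad L\phi=2\ve u^{p-1}(\A-1)g .
\end{equation}
The operator $\A$ is associated with the form $\av{\Gamma(g)}$ in $L^2(\mu)$. Its spectrum is discrete and its kernel consists of the constants. Hence $u$ has Morse index one if and only if
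\begin{equation}\label{Poin}
\Var(g)\le\av{\Gamma(g)}\qquad\text{whenever }ug\in H^1(\Cy).
\end{equation}
For every Killing field $X$ we have $X\ell\in\ker(\A-1)$.

For optimizers, the symmetry in the next lemma is known \cite{CW,LinWang,SW}. The convexity argument in the proof goes back to Pacella \cite{Pac}.

\begin{lemma}\label{Lsym}
Let $\Lambda>\LFS$, and let $u$ be a solution of Morse index one with a maximum at $o$. Then $u$ is symmetric, strictly decreasing in $|t|$ and strictly increasing in $z$. Every element of $\ker(\A-1)$ which is orthogonal to the $N$ functions $\ell_t,\Omega_1\ell,\dots,\Omega_m\ell$ is symmetric.
\end{lemma}

\begin{proof}
Let $\sigma$ be the reflection of $\Cy$ in a slice $\{t=t_0\}$ or in an equator, and let $v=u-u\circ\sigma$. Since $u^{p-1}$ is strictly convex in $u$, we have $Lv<0$ wherever $v\ne0$. If $v$ took positive values in both halves of $\Cy$, the restrictions of $v_+$ to these halves would span a negative plane for $L$. So $v$ has one sign in each half. By the strong maximum principle it is either identically zero or nowhere zero there. Therefore $v\ge0$ in any open half which contains $o$. Varying $\sigma$, we obtain the symmetry and the weak monotonicity.

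The function $u$ depends on $z$, because
\[
L(u_*^{p/2}z)=m\left(1-\Lambda/\LFS\right)u_*^{p/2}z\qquad\text{when }u=u_* .
\]
Thus $-u_t$ and $-\Omega_iu=\omega_iu_z$ are nontrivial nonnegative solutions of $L\phi=0$ in $\{t>0\}$ and $\{\omega_i>0\}$. They are therefore positive there, and they are the first Dirichlet eigenfunctions of these halves. It follows that the odd part of an element of $\ker L$ under any reflection fixing $o$ is a combination of $u_t$ and the $\Omega_iu$. This gives the last assertion.
\end{proof}

\subsection{Heisenberg type identities}

A Killing field $X$ has no divergence, so
\begin{equation}\label{ibp}
p\av{g\,X\ell}=-\av{Xg}.
\end{equation}
Expanding a square, as in the Heisenberg identity of \cite{CFLL}, we find for a Lipschitz function $x$ that
\[
\av{\Big(\sqrt\lambda\,x+\frac p{\sqrt\lambda}X\ell\Big)^2}=\lambda\av{x^2}+\frac{p^2}\lambda\av{(X\ell)^2}-2\av{Xx}.
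\]
The two uncertainties on the right can be bounded from above. For the first one we use \eqref{Poin}. For the second one, $g=X\ell$ satisfies $\av{\Gamma(g)}=\av{g^2}$, and \eqref{ibp} gives
$p\av{g^2}\le\av{g^2}^{1/2}\av{\lambda|X|^2/\rho}^{1/2}$. We have proved the following.

\begin{lemma}\label{LH}
Let $u$ have Morse index one, let $X$ be a Killing field, and let $x$ be $1$-Lipschitz with $\av x=0$. Then
\begin{gather}
p^2\av{(X\ell)^2}\le\lambda\av{|X|^2/\rho},\label{H1}\\
\av{\Big(\sqrt\lambda\,x+\frac p{\sqrt\lambda}X\ell\Big)^2}\le1+\av{|X|^2/\rho}-2\av{Xx}.\label{H2}
\end{gather}
\end{lemma}

\subsection{Kazdan-Warner identities}

Assume that $\Lambda>1/4$, so that $u^2\cosh t$ is integrable. For a unit vector $e$, let
\[
K=(e\cdot\omega)\cosh t,\qquad X=(e\cdot\omega)\sinh t\;\partial_t-\cosh t\;\nabla_\omega(e\cdot\omega),\qquad \mathcal D=X+a_cK .
\]
The symmetric part of $\nabla X$ is $K\,\mathrm{Id}$, and $\Delta K=-2a_cK$. If $v>0$ and $v/u$ is tame, integration by parts therefore yields
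\[
-\int\Delta v\,\mathcal Dv=a_c^2\int Kv^2,\qquad \int v^{q-1}\mathcal Dv=\Big(a_c-\frac Nq\Big)\int Kv^q\quad(q=2,p).
\]
Since $N/p-a_c=2\eta/p$, we arrive at an identity of Kazdan-Warner type \cite{KW}:
\begin{equation}\label{KW}
\int\left(-\Delta v+\Lambda v-v^{p-1}\right)\mathcal Dv=2\eta\int K\Big(\frac{v^p}p-V_*\frac{v^2}2\Big),\qquad V_*:=\frac{\Lambda-a_c^2}{\eta}.
\end{equation}
We apply it to $v=u(1+rg_1+\frac{r^2}2g_2+\frac{r^3}6g_3)$ with tame $g_i$. This function solves \eqref{EL} up to an error $O(r^2)u^{p-1}$ if $(\A-1)g_1=0$. The error is $O(r^4)u^{p-1}$ if in addition
\begin{equation}\label{jet}
(\A-1)g_2=(p-1)g_1^2,\qquad (\A-1)g_3=(p-1)\left(3g_1g_2+(p-3)g_1^3\right).
\end{equation}
Put
\[
\beta=\frac{V_*}{\bar V},\qquad B=\frac{1-\beta\rho}{2\ve}.
\]
Dividing \eqref{KW} by $\eta$ and reading off the terms of order $0$, $1$ and $3$ in $r$, we obtain:

\begin{lemma}\label{LKW}
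For every unit vector $e$ and every $g_1\in\ker(\A-1)$,
\begin{gather}
\beta\av{K\rho}=\tfrac2p\av K,\label{KW0}\\
\av{KBg_1}=0.\label{KW1}
\end{gather}
If $g_2$ and $g_3$ are tame solutions of \eqref{jet}, then
\begin{equation}\label{KW3}
\av{K\left[Bg_3+3(B+1)g_1g_2+(p-1)g_1^3\right]}=0.
\end{equation}
\end{lemma}

The system \eqref{jet} can always be solved in the directions generated by rotations, however large the kernel is.

\begin{lemma}\label{Ljet}
If $g_1$ is a multiple of $\Omega_1\ell$, then \eqref{jet} has tame solutions $g_2,g_3$ orthogonal to $\ker(\A-1)$.
\end{lemma}

\begin{proof}
Write $g_1=\Omega\ell$, where $\Omega$ is a multiple of $\Omega_1$. Differentiating \eqref{EL} shows that $g_i=\Omega^iu/u$ solve \eqref{jet}. Let $h\in\ker(\A-1)$. Applying $\Omega$ to $L(uh)=0$ gives $(\A-1)(\Omega(uh)/u)=(p-1)g_1h$. Hence we may add $h$ to $g_2$, provided that we add $3\Omega(uh)/u$ to $g_3$. Afterwards we may add any element of the kernel to $g_3$.
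\end{proof}

\section{The logarithmic limit}

In this section we consider a sequence of parameters $(N_j,p_j,\Lambda_j)$ with $p_j\to2$ and $\Lambda_j>\LFS$, and solutions $u_j$ of Morse index one with maximum at $o$. We omit the index $j$, take it large, and pass to subsequences freely. Constants do not depend on $j$. Note that $\Lambda\to\infty$ and
\begin{equation}\label{lam}
\lambda>2\ve\Lambda>\frac{2m}{2+\ve}=m-1+\frac{2\eta}{2+\ve}.
\end{equation}
Let $\theta_*=\av\theta$. By monotonicity, $\theta_*\le\pi/2$. We set
\[
s=\sqrt\lambda\,t,\qquad \xi=\sqrt\lambda\,(\theta_*-\theta),\qquad \kappa=\sqrt m\cos\theta_* .
\]
We may assume that either $m$ is fixed or $m\to\infty$, and that each of $\lambda$ and $\kappa$ has a finite or infinite limit.

\subsection{Concentration estimates}

\begin{lemma}\label{Lconc}
For every $q<\infty$ the following hold.
\begin{enumerate}
\item[(i)] $\|\rho-1\|_q+\|\rho^{-1}-1\|_q\to0$.
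\item[(ii)] $\|s\|_q+\|\xi\|_q\le C$, \ $\lambda\av{\sin^2\theta}\le m$, \ and \ $\sqrt\lambda\sin\theta_*\le\sqrt m+1$.
\item[(iii)] $\av{|\nabla\ell|^2}\le C\lambda(1+\kappa)^2$ \ and \ $\|\rho-1\|_{3/2}\le C\ve(1+\kappa)$.
\item[(iv)] If $m\to\infty$, then $\|\cosh t-1\|_q\le C/m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix $k\in\R$. Testing \eqref{EL} with $u\rho^{2k}$ gives $(1-4\ve k)\int\rho^{2k}|\nabla u|^2\le\int\rho^{2k}u^p$. Thus
\[
\Var(\rho^k)\le\av{\Gamma(\rho^k)}\le\frac{2\ve k^2}{1-4\ve k}\av{\rho^{2k}},
\]
and so $\rho^k/\av{\rho^k}\to1$ in $L^2(\mu)$. For $k=1$ this says that $\rho\to1$ in measure. It follows that $\av{\rho^k}\to1$ for every $k$, which gives (i).

(ii) We have $\|g-\av g\|_q\le C_q\|\Gamma(g)^{1/2}\|_q$ for $q\ge2$. To see this, subtract a median from $g$, apply \eqref{Poin} to $|g|^{q/2}\operatorname{sign}g$, and use H\"older's inequality. Since $\Gamma(s)=\Gamma(\xi)=\rho$, the first bound follows from (i). The second is \eqref{Poin} for $\omega_1,\dots,\omega_m$. The third follows from the second and $\|\xi\|_2\le1$.

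(iii) Summing \eqref{H1} over $\partial_t,\Omega_1,\dots,\Omega_m$, we get $p^2\av{|\nabla\ell|^2}\le\lambda\av{(2+mz^2)/\rho}$. As $\sqrt m|z|\le\kappa+C|\xi|$, this proves the first bound. Next,
\[
\Var(\rho^{-1/2})\le\ve^2\lambda^{-1}\av{|\nabla\ell|^2}\le C\ve^2(1+\kappa)^2 .
\]
With $c=\av{\rho^{-1/2}}\to1$, write $\rho-c^{-2}=c^{-2}\rho\,(c+\rho^{-1/2})(c-\rho^{-1/2})$. H\"older's inequality and (i) give $\|\rho-c^{-2}\|_{3/2}\le C\ve(1+\kappa)$. Since $\av\rho=1$, we may replace $c^{-2}$ by $1$.

(iv) For $g=e^{kt}$, identity \eqref{gs} gives $(\Lambda-k^2)\int u^2g^2\le\int u^pg^2$. Hence
\[
\Var(g)\le\frac{k^2}{2\ve(\Lambda-k^2)}\av{g^2}=o(1)\av{g^2}.
\]
Since $g$ has median $1$, $\av{g^2}$ is bounded for each fixed $k$. Now use $\cosh t-1\le t^2\cosh t$, (ii) and \eqref{lam}.
\end{proof}

\subsection{A normal form}

Let $\Log x=(x^{2\ve}-1)/(2\ve)$, so that $\Log x\ge\log x$. We will write \eqref{EL} as
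\begin{equation}\label{NF}
-\Delta G=\varpi\,\Log(H)\,G,\qquad H=Ge^{-Q},\qquad \varpi H^{2\ve}=\rho^{-1},
\end{equation}
on a pointed manifold $M$ of fixed dimension $n$, with $\varpi>0$ and $Q\ge0$.

\emph{If $m$ is fixed}, let $M$ be $\Cy$ with all lengths multiplied by $\sqrt\lambda$ and with base point $o$. Then \eqref{NF} holds with $n=N$, $\varpi=\Lambda/\bar V$, $Q=0$ and $G=\Lambda^{-1/(2\ve)}u$.

\emph{If $m\to\infty$}, let $M$ be the strip $\{0<\theta<\pi\}$ in the Euclidean $(s,\xi)$-plane, with base point $(0,0)$. Thus $n=2$, and functions on $M$ are functions of $(t,\theta)$ on $\Cy$. We have
\begin{equation}\label{betalam}
\beta\lambda=m-1+\frac{2\ve\Lambda-(m-1)}\eta,
\end{equation}
so $\beta>0$ by \eqref{lam}. Define
\[
y=\frac{\beta\lambda\sin^2\theta}{m-3},\qquad
\varpi=\beta\Big(\eta+\frac\tau y\Big),\qquad
Q=\frac1{2\ve}\log\left(\eta y^\tau+\tau y^{-\eta}\right),\qquad
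G=\Big(\frac{y^\tau}{\beta\rho}\Big)^{\frac1{2\ve}}.
\]
Then $Q\ge0$ by the inequality of the arithmetic and geometric means, and
\begin{equation}\label{Phi}
u\,(\sin\theta)^{\frac{m-1}2}=\Phi^{\frac1{2\ve}}G,\qquad \Phi:=V_*^{\eta}\Big(\frac{m-3}{2\ve}\Big)^\tau .
\end{equation}
Conjugation by $(\sin\theta)^{(m-1)/2}$ turns $-\Delta+\Lambda$ into
\[
-\partial_t^2-\partial_\theta^2+\Lambda-a_c^2+\frac{(m-1)(m-3)}{4\sin^2\theta}=-\partial_t^2-\partial_\theta^2+\bar V\varpi .
\]
This gives \eqref{NF}.

In both cases put $Z=\int_MG^2$. For functions $g$ on $M$ we have
\begin{equation}\label{meas}
Z\av{g^2}=\int_M\varpi H^{2\ve}G^2g^2,\qquad Z\av{\Gamma(g)}=\int_MG^2|\nabla g|^2 .
\end{equation}
Let $\BB_R$ be the ball of radius $R$ about the base point. Lemma \ref{Lconc}(ii) gives
\begin{equation}\label{tight}
\mu(M\setminus\BB_R)\le CR^{-2}.
\end{equation}
The next lemma says that $u$ concentrates where the potential $Q$ stays within a bounded distance of its minimum value.

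\begin{lemma}\label{Lloc}
On every ball $\BB_R$, we have $\varpi\to1$ uniformly and $Q+|\nabla Q|\le C_R$. If $m\to\infty$, then $\sqrt\lambda\sin\theta_*=\sqrt m+O(1)$. If $\kappa\to\infty$, then $\beta=1+O(\ve)$.
\end{lemma}

\begin{proof}
Let $m$ be fixed. Testing \eqref{EL} with $u^{p-1}$ and using Lemma \ref{Lconc}(iii), we get
\[
\bar V\le\av V=\Lambda+(p-1)\av{|\nabla\ell|^2}\le\Lambda+C\ve\bar V .
\]
So $\varpi\to1$. From now on let $m\to\infty$.

Suppose first that $\kappa\to\infty$, and take $K=z\cosh t$. By Lemma \ref{Lconc},
\begin{equation}\label{Kconc}
\|\sqrt m\,K-\kappa\|_q\le C_q .
\end{equation}
Hence $\sqrt m\av K=\kappa+O(1)$ and
\[
\sqrt m\av{K(\rho-1)}=\av{(\sqrt m\,K-\kappa)(\rho-1)}=O(\ve\kappa).
\]
Now \eqref{KW0} gives $\beta=1+O(\ve)$. Multiplying \eqref{NF} by $G$ and integrating, we obtain
\[
1\ge\av{\rho\varpi}=\beta\eta+\tau\,\frac{m-3}\lambda\av{\frac\rho{\sin^2\theta}}.
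\]
Here $1-\beta\eta=\tau+O(\ve)=\tau(1+O(1/m))$. Jensen's inequality for the probability measure $\rho\,d\mu$ therefore gives $\sqrt\lambda\av{\rho\sin\theta}\ge\sqrt{m-C}$. The left side differs from $\sqrt\lambda\sin\theta_*$ by at most $\av{\rho|\xi|}\le C$. With Lemma \ref{Lconc}(ii) we conclude that $\sqrt\lambda\sin\theta_*=\sqrt m+O(1)$. Thus
\begin{equation}\label{y1}
|y-1|\le C_R\,m^{-1/2}\quad\text{on }\BB_R .
\end{equation}

Suppose next that $\kappa$ is bounded. Then $\sin^2\theta=1-O(1/m)$, both on $\BB_R$ and on average. Lemma \ref{Lconc}(ii) and \eqref{lam} give $m-1<2\ve\Lambda<\lambda\le m+C$. So again $\sqrt\lambda\sin\theta_*=\sqrt m+O(1)$, and \eqref{betalam} yields
\begin{equation}\label{y2}
-\frac{C_R}m\le y-1\le\frac{C_R}{\eta m}\quad\text{on }\BB_R .
\end{equation}

Finally,
\[
\varpi=\frac{m-3}{\lambda\sin^2\theta}\left(1+\eta(y-1)\right),\qquad
y\frac{dQ}{dy}=\frac{m-1}4\cdot\frac{\eta(y-1)}{1+\eta(y-1)} .
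\]
Since $Q=0$ at $y=1$, the second formula gives $Q\le Cm\eta(y-1)^2/y$ for $y\ge1/2$. Also $|\partial_\xi\log y|\le Cm^{-1/2}$ on $\BB_R$. The claims about $\varpi$ and $Q$ now follow from either \eqref{y1} or \eqref{y2}.
\end{proof}

\subsection{Compactness}

The manifolds $M$ converge on compact sets to $M_\infty=\R\times M'$. Here $M'=\R$ if $m\to\infty$. If $m$ is fixed, then $M'=\R^m$ when $\lambda\to\infty$, and $M'$ is the sphere of radius $\sqrt{\lambda_0}$ when $\lambda\to\lambda_0<\infty$. For functions on $M$, we write $g\to g_\infty$ if the convergence holds in $L^2_{\rm loc}$ and
\[
\lim_{R\to\infty}\limsup_{j\to\infty}\av{g^2\mathbf 1_{M\setminus\BB_R}}=0 .
\]

\begin{lemma}\label{Lcomp}
Along a subsequence, $G$ converges in $C^1_{\rm loc}$ to a function $G_\infty>0$, and $Z\to Z_\infty=\int G_\infty^2\in(0,\infty)$. Every sequence of functions on $M$ with $\av{g^2+\Gamma(g)}\le C$ has a subsequence along which $g\to g_\infty$.
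\end{lemma}

\begin{proof}
\emph{Step 1: $G$ is locally bounded.} Let $T=(\Log G)_+^{1/2}$, and let $|x|$ denote the distance to the base point. Suppose that the maximum of $(R-|x|)T(x)$ over $\BB_R$ tends to infinity, and let it be attained at $x_j$. Then $T_j:=T(x_j)\to\infty$, and $T\le2T_j$ on the ball of radius $(R-|x_j|)/2$ about $x_j$. After dilation by $T_j$, these balls exhaust $\R^n$. The function $\tilde G=G/G(x_j)$ satisfies
\[
-\Delta\tilde G=\varpi\left[1+(2\ve+T_j^{-2})\Log(\tilde Ge^{-Q})\right]\tilde G .
\]
The right side is at most $5\tilde G$, because $T\le2T_j$ and $Q\ge0$. It is at least $-C(1+\tilde G)$, because $\Log\ge\log$. By Harnack's inequality for $1+\tilde G$, the functions $\tilde G$ are locally bounded. They converge to a nontrivial nonnegative solution of $-\Delta v=v$ in $\R^n$. Testing with the first Dirichlet eigenfunction of a large ball shows that there is no such solution.

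By elliptic estimates, $G\to G_\infty\ge0$ in $C^1_{\rm loc}$, where
\begin{equation}\label{logeq}
-\Delta G_\infty=(\log G_\infty-Q_\infty)\,G_\infty
\end{equation}
and $Q_\infty$ is the local uniform limit of $Q$. Choosing $R$ with $\mu(\BB_R)\ge1/2$, we also get $Z\le2\int_{\BB_R}\varpi G^p\le C$.

\emph{Step 2: a Sobolev inequality.} For $\psi\in H^1_0(M)$,
\begin{equation}\label{Sob}
\Big(\int_M\varpi|\psi|^{\frac{2n}{n-1}}\Big)^{\frac{n-1}n}\le C\int_M\left(|\nabla\psi|^2+\varpi\psi^2\right).
\end{equation}
For fixed $m$ this is the usual Sobolev inequality, since the radius of the cylinder is bounded below. On the strip, apply $\|F\|_{L^2(\R^2)}\le\|\nabla F\|_{L^1(\R^2)}$ to $F=\sqrt\varpi\,\psi^2$. Then use $|\nabla\sqrt\varpi|\le\sqrt\varpi/(\sqrt\lambda\sin\theta)$, the Cauchy-Schwarz inequality, and the one-dimensional Hardy inequality $\int\psi^2/(\lambda\sin^2\theta)\le C\int\psi_\xi^2$.

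\emph{Step 3: the tails.} Fix $A\ge0$. For small $\ve$ and all $x>0$,
\[
\Log x+Ax^{2\ve}\le-1+C_Ax^{p/n}.
\]
Indeed, the left side is below $-1$ for $x\le e^{-A-2}$, and it never exceeds $x^{2\ve}(A+\log_+x)$. Let $g$ be supported in a set $\Sigma\subset M$ and let $\psi=Gg$. Since $H\le G$, we have $\int_\Sigma\varpi H^p\le Z\mu(\Sigma)$. By \eqref{NF}, \eqref{meas}, H\"older's inequality and \eqref{Sob},
\begin{align}
Z\av{\Gamma(g)-Ag^2}&=\int_M\left(|\nabla\psi|^2-\varpi\left(\Log H+AH^{2\ve}\right)\psi^2\right)\notag\\
&\ge\left(1-C_A'\left(Z\mu(\Sigma)\right)^{1/n}\right)\int_M\left(|\nabla\psi|^2+\varpi\psi^2\right).\label{tail}
\end{align}
There are no boundary terms on the strip, since $G$ vanishes to order $(m-1)/2$ on its boundary.

The choice $g=1$, $A=0$ shows that $Z$ is bounded below. By \eqref{tight}, $G_\infty\not\equiv0$. The strong maximum principle of V\'azquez \cite{Vaz} covers absorption terms of size $G|\log G|$, so $G_\infty>0$. Hence $\rho\to1$ locally uniformly, and $Z\to\int G_\infty^2$ by \eqref{meas} and \eqref{tight}.

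For any $A>0$, \eqref{tight} and \eqref{tail} provide $R\ge1$ such that $A\av{g^2}\le\av{\Gamma(g)}$ for all $g$ vanishing on $\BB_R$. With a cutoff function we deduce, for arbitrary $g$ and large $j$, that
\[
\av{g^2\mathbf 1_{M\setminus\BB_{2R}}}\le CA^{-1}\av{g^2+\Gamma(g)},
\]
where $C$ does not depend on $A$. Rellich's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $u$ be an optimizer which solves \eqref{EL} and has its maximum at $o$. Then $S_{a,b}=(\int u^p)^{1-2/p}$, and by \eqref{Phi},
\[
\int_\Cy u^p=\bar V\int_\Cy u^2=\frac{Z\,|\Sp^{m-1}|}{2\ve}\,\Phi^{1/\ve}.
\]
This is the stated formula. If the bounds on $Z$ failed, there would be a sequence with $N\to\infty$, hence $p\to2$, along which $Z\to0$ or $Z\to\infty$. Lemma \ref{Lcomp} excludes this.
\end{proof}

Let $d\mu_\infty=Z_\infty^{-1}G_\infty^2\,dx$, and let $\A_\infty=-G_\infty^{-2}\operatorname{div}(G_\infty^2\nabla\,\cdot\,)$ with form domain $H^1(\mu_\infty)$. Compactly supported functions are dense in this space, so \eqref{Poin} passes to the limit. We shall also use the following consequence of \eqref{tight}. If a sequence converges locally in measure and is bounded in $L^q(\mu)$ for some $q>1$, then its averages converge to the $\mu_\infty$-average of the limit.

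\begin{lemma}\label{Lres}
Let the potentials $P\ge0$ converge locally uniformly to a constant $k$. Let $r\to r_\infty$, with $r$ bounded in every $L^q(\mu)$, $q<\infty$. For each $j$, let $g$ be a bounded weak solution of $(\A+P-1)g=r$ on $M$ which is even in $s$.
\begin{enumerate}
\item[(i)] If $\|g\|_2$ is bounded, then $\|g\|_q$ is bounded for every $q<\infty$. Along a subsequence, $g\to g_\infty\in H^1(\mu_\infty)$ and $(\A_\infty+k-1)g_\infty=r_\infty$.
\item[(ii)] Suppose that $g$ is orthogonal to finitely many convergent sequences whose limits span the part of $\ker(\A_\infty+k-1)$ which is even in $s$. Then $\|g\|_2$ is bounded, and $g_\infty$ is the unique solution orthogonal to the kernel.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Testing with $g$ bounds $\av{\Gamma(g)}$, so Lemma \ref{Lcomp} gives the convergence. Suppose that $\|g\|_q\to\infty$ for some $q>2$, and let $v=(|g|/\|g\|_q)^{q/2}$. Testing with $|g|^{q-2}g$ gives $\av{\Gamma(v)}\le C$. But $\av{v^2}=1$ and $v\to0$ in measure, which contradicts Lemma \ref{Lcomp}.

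(ii) If $\|g\|_2\to\infty$, then by (i) the functions $g/\|g\|_2$ converge to an even unit vector in the kernel. This vector is also orthogonal to the kernel, which is impossible. So (i) applies to $g$, and the orthogonality passes to the limit.
\end{proof}

\begin{lemma}\label{Lprod}
The function $e^{s^2/4}G_\infty$ does not depend on $s$. Suppose that $M'$ is the $\xi$-line or a sphere, and let $h\ne0$ be a symmetric element of $\ker(\A_\infty-1)$. Then $h$ is a monotone function of $\xi$, respectively of $z$, and
\begin{equation}\label{cov}
\int\Psi h\,d\mu_\infty\ne0
\end{equation}
for every nonconstant monotone function $\Psi\in L^2(\mu_\infty)$ of that variable. In particular, $h$ is unique up to a constant factor.
\end{lemma}

\begin{proof}
By \eqref{H2} with $x=t$ and $X=\partial_t$, we have $\|s+p\ell_s\|_2\to0$. Hence $\partial_s\log G_\infty=-s/2$. So $\A_\infty$ is the sum of $-\partial_s^2+s\partial_s$ and a nonnegative operator on $M'$. The even Hermite polynomials have eigenvalues $0,2,4,\dots$, and therefore $h$ does not depend on $s$.

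Now $h$ is a function of one variable, has mean zero, and gives equality in the Poincar\'e inequality of $\mu_\infty$. A primitive of $|h'|$ has the same energy. Unless $h$ is monotone, it has strictly larger variance, as one sees from $\Var(h)=\frac12\iint(h(x)-h(x'))^2d\mu_\infty d\mu_\infty$. So $h$ is monotone. The corresponding formula for the covariance gives \eqref{cov}. Finally, by \eqref{cov} no two such functions $h$ are orthogonal.
\end{proof}

\section{The nondegeneracy and the uniqueness of the optimizers}

We first prove the nondegeneracy assertion of Theorem \ref{T1}.

\begin{theorem}\label{Tnd}
There is a universal $p_0>2$ such that, if $p<p_0$ and $\Lambda>\LFS$, every solution of \eqref{EL} of Morse index one is nondegenerate.
\end{theorem}

Suppose that this is false. Then there is a sequence as in Section 3 which consists of degenerate solutions. By Lemma \ref{Lsym} there are symmetric functions $h\in\ker(\A-1)$ with $\|h\|_2=1$. By Lemma \ref{Lres}(i), $h$ is bounded in every $L^q(\mu)$, and
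\[
h\to h_\infty\ne0,\qquad\A_\infty h_\infty=h_\infty .
\]
We reach a contradiction in each of the five possible cases.

\subsection{The nondegeneracy in high dimensions}

Here $m\to\infty$.

\medskip
\emph{Case 1: $\kappa\to\infty$.} By Lemmas \ref{Lconc}(iii) and \ref{Lloc}, $B/\kappa$ is bounded in $L^{3/2}(\mu)$. We have $\nabla B=\beta\rho\nabla\ell$. By \eqref{Phi} and Lemmas \ref{Lloc} and \ref{Lcomp}, locally uniformly,
\[
\ell_s=O(1),\qquad \ell_\xi=\partial_\xi\log G+\frac{(m-1)\cos\theta}{2\sqrt\lambda\sin\theta}=\frac\kappa2\,(1+o(1)).
\]
So $B/\kappa$ converges locally uniformly to $\xi/2+c$ for some constant $c$. For $K=z\cosh t$, \eqref{Kconc} shows that $\sqrt m\,K/\kappa\to1$ in every $L^q(\mu)$. Passing to the limit in \eqref{KW1} with $g_1=h$, we get
\[
\int(\xi/2+c)\,h_\infty\,d\mu_\infty=0 .
\]
This contradicts \eqref{cov}.

\medskip
\emph{Case 2: $\kappa$ is bounded.} Let $\omega'=(\omega_1,\dots,\omega_m)/\sin\theta\in\Sp^{m-1}$ and $Y=\sqrt m\,\omega_1'$. Under $\mu$, the variable $Y$ is independent of $(t,\theta)$, with
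\[
\av{Y^2}=1,\qquad\nu:=\av{Y^4}=\frac{3m}{m+2}\to3 .
\]
On the coefficient of a spherical harmonic of degree $k$ in $\omega'$, the operator $\A$ acts as $\A+P_k$, where
\[
P_k=\frac{k(k+m-2)\rho}{\lambda\sin^2\theta}\to k\quad\text{locally uniformly.}
\]
Let $g_1=\gamma_1Y$ be the multiple of $\Omega_1\ell$ with $\gamma_1\ge0$ and $\|\gamma_1\|_2=1$. Since $(\A+P_1-1)\gamma_1=0$, Lemma \ref{Lres}(i) gives $\gamma_1\to1$ in every $L^q(\mu)$.

Let $g_2$ and $g_3$ be given by Lemma \ref{Ljet}. They are even in $t$. As $Y^2-1$ is a spherical harmonic of degree $2$, we have $g_2=\gamma_0+\gamma_2(Y^2-1)$ with symmetric coefficients satisfying
\[
(\A-1)\gamma_0=(\A+P_2-1)\gamma_2=(p-1)\gamma_1^2,\qquad\av{\gamma_0h}=0 .
\]
By Lemma \ref{Lprod}, $h_\infty$ spans the even part of $\ker(\A_\infty-1)$. This is where the degeneracy enters. The operator $\A_\infty+1$ has no kernel. So Lemma \ref{Lres} gives $\gamma_0\to-1$ and $\gamma_2\to1$ in every $L^q(\mu)$.

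Let $\gamma_3$ and $\zeta$ be the averages of $Yg_3$ and $Yg_1g_2$ over $\omega'$. Then
\[
\zeta=\gamma_1\left(\gamma_0+(\nu-1)\gamma_2\right)\to1,
\]
and \eqref{jet} gives
\[
(\A+P_1-1)\gamma_3=(p-1)\left(3\zeta+(p-3)\nu\gamma_1^3\right)\to0,\qquad\av{\gamma_3\gamma_1}=0 .
\]
By Lemma \ref{Lres} again, $\gamma_3\to0$ in every $L^q(\mu)$.

We now take $e=e_1$ in Lemma \ref{LKW}. Then $\sqrt m\,K=\chi Y$, where $\chi=\sin\theta\cosh t\to1$ in every $L^q(\mu)$. Identity \eqref{KW1} reads $\av{\chi\gamma_1B}=0$, that is, $\beta\av{\chi\gamma_1\rho}=\av{\chi\gamma_1}$. Since $\|\rho-1\|_{3/2}\le C\ve$, it follows that $\beta=1+O(\ve)$. Thus $B$ is bounded in $L^{3/2}(\mu)$, and $\av B\to0$. Finally, \eqref{KW3} becomes
\[
\av{\chi\left[B\gamma_3+3(B+1)\zeta+(p-1)\nu\gamma_1^3\right]}=0 .
\]
The left side tends to $0+3+3=6$, a contradiction.

\subsection{The nondegeneracy in a fixed dimension}

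Here $m$ is fixed and $Q_\infty=0$.

\medskip
\emph{Case 3: $\lambda\to\infty$.} The functions $s$ and $x_i=\sqrt\lambda\,\omega_i$ become Euclidean coordinates on $M_\infty=\R^N$. Moreover $\lambda^{-1/2}\Omega_i\to\partial_{x_i}$, $|\Omega_i|\le1$ and $\av{\Omega_i\omega_i}=\av z\to1$. By \eqref{H2}, $\partial_{x_i}\log G_\infty=-x_i/2$. So $\mu_\infty$ is the standard Gaussian measure, and $h_\infty$ is a nonzero linear function. But $h_\infty$ is even in every coordinate, a contradiction.

\medskip
It remains to consider $\lambda\to\lambda_0<\infty$. By \eqref{lam}, $\lambda_0\ge m$. By Lemma \ref{Lprod} and \eqref{logeq}, we have $G_\infty=\exp(\frac12-\frac{s^2}4+l(z))$, where $l$ is smooth on $[-1,1]$, $v:=l'\ge0$, and
\begin{equation}\label{ode}
(1-z^2)(v'+v^2)-mzv+\lambda_0l=0 .
\end{equation}

\emph{Case 4: $\lambda\to\lambda_0$ and $v\not\equiv0$.} We claim that $v'\le0$. Let $F=(1-z^2)^{(m+2)/2}e^{2l}v'$, which vanishes at $z=\pm1$. Differentiating \eqref{ode} gives
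\[
F'=(1-z^2)^{m/2}e^{2l}\,v\,(2zv+m-\lambda_0).
\]
Thus $F\le0$ on $[-1,0]$. On a maximal interval in $(0,1)$ where $F>0$, the derivative $F'$ would have the sign of the increasing function $2zv+m-\lambda_0$. This is impossible, because $F$ vanishes at both ends of the interval. The claim follows.

Let $k=2/(m+2)$ and
\[
\Psi=\lambda_0(1-\A_\infty)e^{-kl}=e^{-kl}\left[\lambda_0+k\lambda_0l-k(1-k)(1-z^2)v^2\right].
\]
Then $\int\Psi h_\infty\,d\mu_\infty=0$. We differentiate $\Psi$ and eliminate $\lambda_0l$ by \eqref{ode}. The terms containing $zv$ cancel by the choice of $k$, and we are left with
\[
\Psi'=k\,v\,e^{-kl}(1-z^2)\left[k(2-k)v^2-(2-3k)v'\right].
\]
Since $3k\le2$, the function $\Psi$ is nondecreasing and nonconstant. This contradicts \eqref{cov}.

\medskip
\emph{Case 5: $\lambda\to\lambda_0$ and $v\equiv0$.} The marginal of $\mu_\infty$ on the sphere is uniform and its first nonzero eigenvalue is $1$, so $\lambda_0=m$. The part of $\ker(\A_\infty-1)$ which is even in $s$ is spanned by $\omega_1,\dots,\omega_m,z$. By Lemma \ref{Lres}(i) and parity, these functions are limits of multiples of $\Omega_1\ell,\dots,\Omega_m\ell,h$. Choose a multiple $g_1$ of $\Omega_1\ell$ with $g_1\to\omega_1$, and take $g_2,g_3$ from Lemma \ref{Ljet}. By Lemma \ref{Lres},
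\[
g_2\to(\A_\infty-1)^{-1}\omega_1^2=\frac{N-1}{N+1}\Big(\omega_1^2-\frac1N\Big)-\frac1N .
\]
Pairing the second equation of \eqref{jet} with $g_1$ gives $\av{3g_1^2g_2+(p-3)g_1^4}=0$. The mean of $\omega_1^4$ on the sphere is $3/(N(N+2))$, so the left side tends to
\[
\frac{6(N-1)^2}{N^2(N+1)(N+2)}-\frac3{N^2}-\frac3{N(N+2)}=-\frac{24}{N(N+1)(N+2)}\ne0 .
\]
The nonvanishing of this number reflects the quartic stability of the logarithmic Sobolev inequality on the sphere \cite{BDS}. This last contradiction proves Theorem \ref{Tnd}. \qed

\subsection{The uniqueness}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $N$ and $p<p_0$. For $\Lambda>\LFS$, let $\mathcal G_\Lambda$ be the set of solutions of Morse index one with maximum at $o$. Up to the symmetries it contains every nonzero optimizer. We must show that it has only one element.

\emph{Step 1: compactness.} Let $u_j\in\mathcal G_{\Lambda_j}$ with $\Lambda_j\to\Lambda\in[\LFS,\infty)$. Since $p$ is subcritical, the blow-up argument of Gidas and Spruck \cite{GS} bounds $u_j$ uniformly. Also $u_j(o)^{p-2}\ge\Lambda_j$. So a subsequence converges locally to a bounded positive solution $u$ of the differential equation. The limit is nonincreasing in $|t|$ and has index at most one.

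If $u$ did not tend to $0$ as $|t|\to\infty$, then by \eqref{gs} the functions $u\chi(t)$, with slowly varying cutoffs $\chi$, would give infinitely many negative directions with disjoint supports. So $u\to0$ at infinity. By monotonicity, $u_j^{p-2}\le\Lambda_j/2$ outside a fixed compact set. Hence the $u_j$ decay exponentially, uniformly in $j$, and $u_j\to u$ in $H^1(\Cy)$. If $\Lambda>\LFS$, then $u\in\mathcal G_\Lambda$. If $\Lambda=\LFS$, then $u=u_*$ by the theorem of Dolbeault, Esteban and Loss.

\emph{Step 2: continuation.} Let $u\in\mathcal G_\Lambda$. By Theorem \ref{Tnd}, $L$ is invertible on symmetric functions. We apply the implicit function theorem to $v=(-\Delta+\Lambda')^{-1}v_+^{p-1}$. For $\Lambda'$ near $\Lambda$, it gives a unique symmetric solution near $u$, which is positive and nonradial.

The eigenvalues of $\A$ vary continuously along this curve. At $u$ they are $0$, then $1$ with multiplicity $N$, then larger numbers. The Killing fields keep the multiplicity of $1$ at least $N$, so the index remains one. By Lemma \ref{Lsym} the new solution has a single maximum point. By symmetry this point is $(0,\pm e_N)$. The condition $\int zu^2>0$ persists, so the point is $o$.

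By Steps 1 and 2, every element of $\mathcal G_\Lambda$ lies on a continuous curve $\Lambda'\mapsto u(\Lambda')\in\mathcal G_{\Lambda'}$ defined on $(\LFS,\infty)$. Two such curves coincide if they meet. Each tends to $u_*$ as $\Lambda'\downarrow\LFS$.

\emph{Step 3: the bifurcation point.} After rescaling $t$ and $u$, equation \eqref{EL} becomes
\[
-v_{tt}-\Lambda^{-1}\Delta_\omega v+v=v_+^{p-1}.
\]
Its radial solution $v_*$ does not depend on $\Lambda$. At $\LFS$ the symmetric part of the kernel of the linearization is spanned by $\phi=v_*^{p/2}z$; see \cite{FS,FP}. The transversality condition holds because $\int|\nabla_\omega\phi|^2\ne0$. By the theorem of Crandall and Rabinowitz \cite[Theorem 1.7]{CR}, the nonradial symmetric solutions $(\Lambda,v)$ near $(\LFS,v_*)$ form a single curve, parametrized by $r=\int zv_*v$.

Along each curve from Step 2, $r$ is continuous and positive, and it tends to $0$ as $\Lambda'\downarrow\LFS$. So any two of these curves take a common small value of $r$ near the bifurcation point. They meet there, and hence they coincide.
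\end{proof}

\section{The stability of the Caffarelli-Kohn-Nirenberg inequalities}

We now allow all parameters in \eqref{range}. On $H^1(\Cy)$, let
\[
\|v\|^2=\int_\Cy(|\nabla v|^2+\Lambda v^2),\qquad J(v)=\|v\|^2\Big(\int_\Cy|v|^p\Big)^{-2/p},
\]
and let $E$ be the image of $E_{a,b}$.

\begin{lemma}\label{Llocal}
Let $u$ be an optimizer which solves \eqref{EL}. There are $c>0$ and $\alpha\ge2$ such that
\[
J(v)-S_{a,b}\ge c\,\dist(v,E)^\alpha
\]
for all $v$ near $u$. If $u$ is nondegenerate, one can take $\alpha=2$.
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the orthogonal complement of $\R u\oplus\ker L$ in $H^1(\Cy)$, and let $\Pi$ be the projection onto it. By homogeneity we may assume that $v=u+\phi+\psi$, with small $\phi\in\ker L$ and $\psi\in\mathcal W$. The functional $J$ is $C^2$. Its Hessian at $u$ on $\mathcal W$ is a positive multiple of the form of $L$, which is coercive there. Hence there is a unique small $\psi(\phi)\in\mathcal W$, of class $C^1$ in $\phi$, for which
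\begin{equation}\label{LS}
\Pi\Big[v-\frac{\|v\|^2}{\int|v|^p}\,(-\Delta+\Lambda)^{-1}|v|^{p-2}v\Big]=0 .
\end{equation}
With $I(\phi)=J(u+\phi+\psi(\phi))-S_{a,b}\ge0$, we have
\begin{equation}\label{split}
J(u+\phi+\psi)-S_{a,b}\ge I(\phi)+c\|\psi-\psi(\phi)\|^2 .
\end{equation}
The zeros of $I$ correspond exactly to the optimizers near $u$.

If $u$ is nondegenerate, then $\ker L$ is the tangent space to the orbit of $u$ under the isometries of $\Cy$. So the zeros of $I$ fill a neighborhood of $0$, and \eqref{split} gives the claim with $\alpha=2$.

In general, consider the Banach space $\mathcal X=\{v\in H^1(\Cy):v/u\in L^\infty\}$. It contains $\ker L$ by \eqref{decay}. The maximum principle gives $|(-\Delta+\Lambda)^{-1}(u^{p-1}g)|\le u\sup|g|$. By the binomial series, the left side of \eqref{LS} is therefore analytic near $u$ in $\mathcal X$. Its derivative in $\psi$ at $u$ is $(-\Delta+\Lambda)^{-1}L$, which is invertible on $\mathcal W$. It is also invertible on $\mathcal X\cap\mathcal W$. Indeed, if it maps $\psi$ to $f\in\mathcal X$, then $L(\psi-f)=(p-1)Vf$, and \eqref{decay} applies.

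By the analytic implicit function theorem, $I$ is real analytic on a neighborhood of $0$ in the finite-dimensional space $\ker L$. The inequality of \L ojasiewicz \cite{Loj} states that $I(\phi)\ge c\,\dist(\phi,I^{-1}(0))^\alpha$ near $0$, for some $\alpha\ge2$. Since $\psi(\cdot)$ is Lipschitz, the claim follows from \eqref{split}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Normalized minimizing sequences for $J$ are relatively compact in $H^1(\Cy)$ up to translations \cite{CW}; see also \cite[Section 2]{FP}. In particular, the optimizers which solve \eqref{EL} form a compact set modulo translations. Cover this set by finitely many neighborhoods from Lemma \ref{Llocal}, and let $\alpha$ be the largest of their exponents. Under the assumptions of Theorem \ref{T1} we can take $\alpha=2$.

If \eqref{stab} failed, there would be $v_j\notin E$ with $\|v_j\|=1$ and
\[
J(v_j)-S_{a,b}=o\left(\dist(v_j,E)^\alpha\right).
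\]
Since $\dist(v_j,E)\le1$, this is a minimizing sequence. After translations and multiplication by a constant, a subsequence enters one of our neighborhoods. This contradicts Lemma \ref{Llocal}.

Finally, the deficit is $C^2$ near a nonzero optimizer, and it vanishes together with its gradient on $E\setminus\{0\}$. So it is at most $C\dist(v,E)^2$ there, and no exponent smaller than $2$ is possible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BE} G. Bianchi, H. Egnell, A note on the Sobolev inequality, J. Funct. Anal. 100 (1991), 18--24.

\bibitem{BL} H. Brezis, E. H. Lieb, Sobolev inequalities with remainder terms, J. Funct. Anal. 62 (1985), 73--86.

\bibitem{BDS} G. Brigati, J. Dolbeault, N. Simonov, Logarithmic Sobolev and interpolation inequalities on the sphere: constructive stability results, arXiv:2211.13180.

\bibitem{CKN} L. Caffarelli, R. Kohn, L. Nirenberg, First order interpolation inequalities with weights, Compositio Math. 53 (1984), 259--275.

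\bibitem{CW} F. Catrina, Z.-Q. Wang, On the Caffarelli-Kohn-Nirenberg inequalities: sharp constants, existence (and nonexistence), and symmetry of extremal functions, Comm. Pure Appl. Math. 54 (2001), 229--258.

\bibitem{CFLL} C. Cazacu, J. Flynn, N. Lam, G. Lu, Caffarelli-Kohn-Nirenberg identities, inequalities and their stabilities, J. Math. Pures Appl. 182 (2024), 253--284.

\bibitem{CR} M. G. Crandall, P. H. Rabinowitz, Bifurcation from simple eigenvalues, J. Funct. Anal. 8 (1971), 321--340.

\bibitem{DLLN} A. X. Do, N. Lam, G. Lu, V. H. Nguyen, Caffarelli-Kohn-Nirenberg and weighted Gaussian Poincar\'e inequalities: a complete characterization of sharp $L^2$ stability and $L^p$ extensions, arXiv:2606.08939.

\bibitem{DE} J. Dolbeault, M. J. Esteban, Branches of non-symmetric critical points and symmetry breaking in nonlinear elliptic partial differential equations, arXiv:1304.4000.

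\bibitem{DEFFL} J. Dolbeault, M. J. Esteban, A. Figalli, R. L. Frank, M. Loss, Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence, Camb. J. Math. 13 (2025).

\bibitem{DEL} J. Dolbeault, M. J. Esteban, M. Loss, Rigidity versus symmetry breaking via nonlinear flows on cylinders and Euclidean spaces, Invent. Math. 206 (2016), 397--440.

\bibitem{ENS} M. Engelstein, R. Neumayer, L. Spolaor, Quantitative stability for minimizing Yamabe metrics, Trans. Amer. Math. Soc. Ser. B 9 (2022), 395--414.

\bibitem{FLZ} S. Fan, G.-D. Li, J. Zhang, Symmetry and symmetry breaking for the general-$p$ Caffarelli-Kohn-Nirenberg inequality, arXiv:2611.38792.

\bibitem{FS} V. Felli, M. Schneider, Perturbation results of critical elliptic equations of Caffarelli-Kohn-Nirenberg type, J. Differential Equations 191 (2003), 121--142.

\bibitem{FL} R. L. Frank, E. Lenzmann, Uniqueness of non-linear ground states for fractional Laplacians in $\R$, Acta Math. 210 (2013), 261--318.

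\bibitem{FP} R. L. Frank, J. W. Peteranderl, Degenerate stability of the Caffarelli-Kohn-Nirenberg inequality along the Felli-Schneider curve, Calc. Var. Partial Differential Equations 63 (2024); arXiv:2308.07917.

\bibitem{GS} B. Gidas, J. Spruck, A priori bounds for positive solutions of nonlinear elliptic equations, Comm. Partial Differential Equations 6 (1981), 883--901.

\bibitem{KW} J. L. Kazdan, F. W. Warner, Scalar curvature and conformal deformation of Riemannian structure, J. Differential Geom. 10 (1975), 113--134.

\bibitem{LiWei} H. Li, J. Wei, Sharp dimensional dependence of the stability constants in the Caffarelli-Kohn-Nirenberg inequality, arXiv:2610.41474.

\bibitem{Lin} C.-S. Lin, Uniqueness of least energy solutions to a semilinear elliptic equation in $\R^2$, Manuscripta Math. 84 (1994), 13--19.

\bibitem{LinWang} C.-S. Lin, Z.-Q. Wang, Symmetry of extremal functions for the Caffarelli-Kohn-Nirenberg inequalities, Proc. Amer. Math. Soc. 132 (2004), 1685--1691.

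\bibitem{Loj} S. \L ojasiewicz, Ensembles semi-analytiques, IHES lecture notes, 1965.

\bibitem{Pac} F. Pacella, Symmetry results for solutions of semilinear elliptic equations with convex nonlinearities, J. Funct. Anal. 192 (2002), 271--282.

\bibitem{SW} D. Smets, M. Willem, Partial symmetry and asymptotic behavior for some elliptic variational problems, Calc. Var. Partial Differential Equations 18 (2003), 57--75.

\bibitem{Vaz} J. L. V\'azquez, A strong maximum principle for some quasilinear elliptic equations, Appl. Math. Optim. 12 (1984), 191--202.

\bibitem{WZ} Z.-Q. Wang, C. Zhang, Convergence from power-law to logarithm-law in nonlinear scalar field equations, Arch. Ration. Mech. Anal. 231 (2019), 45--61.

\bibitem{WW22} J. Wei, Y. Wu, On the stability of the Caffarelli-Kohn-Nirenberg inequality, Math. Ann. 384 (2022), 1509--1546.

\bibitem{WW24} J. Wei, Y. Wu, Stability of the Caffarelli-Kohn-Nirenberg inequality: the existence of minimizers, Math. Z. 308 (2024).

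\end{thebibliography}

\end{document}
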